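\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Reg}{\mathrm{Regret}}
\newcommand{\tr}[1]{\langle #1\rangle}

\title{Achieving the Bayes Risk with Unknown Noise: An Instrumental Variable Approach to Empirical Bayes with Replicates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Empirical Bayes methods denoise many parallel measurements by imitating an oracle that knows how the underlying signals are distributed. They usually require the distribution of the noise. When that distribution is unknown and each signal is measured $K$ times, regression methods dating from 1957 set one measurement aside and imitate an oracle that sees only $K-1$. Deconvolution methods use all $K$ measurements, but they solve an ill-posed problem whose rates are logarithmic for Gaussian noise. We show that neither cost is necessary when the errors are additive, independent and identically distributed. Our procedure uses the replicates as instruments for one another, one frequency at a time. It works because the quantity to be estimated is negligible wherever all the instruments are weak. For every $K\ge2$, the oracle's rule is identified even when the signal and noise distributions are not. For bounded signals and light-tailed noise of smoothness $\beta$, we prove that the minimax regret from $n$ units is $n^{-2\beta/(2\beta+1)+o(1)}$, the rate of direct density estimation in one dimension. For Gaussian or logistic noise convolved with an arbitrary unknown bounded error, the regret is $n^{-1+o(1)}$.
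\end{abstract}

\section{Introduction}

Many studies produce noisy measurements of a large number of parallel quantities, such as the effects of online experiments or the scores that prediction models assign to documents. Empirical Bayes \citep{robbins} improves on the raw measurements by learning, from all units together, the posterior mean that an oracle with knowledge of the signal distribution would report. Its success is measured by \textit{regret}, the excess mean squared error over that oracle. For Gaussian noise of known variance, regret of order $1/n$ is attainable up to logarithms \citep{jiang}.

In applications, the noise distribution is often unknown and may be skewed. What researchers have instead is replication: each unit is measured $K\ge2$ times. There are two established ways to use it. The first regresses one replicate on the others \citep{johns,krutchkoff,coey,aurora}. This avoids modeling the noise, but it learns the oracle for $K-1$ replicates, so its regret against the full oracle does not vanish. The second estimates the signal and noise distributions by deconvolution \citep{li,comte} and then applies Bayes' rule. Its guarantees need further identifying conditions and are logarithmic in $n$ for Gaussian noise.

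The last replicate has thus been given up since \citet{johns}, or recovered only through an ill-posed problem. To our knowledge, it has remained open whether the full oracle can be matched at a polynomial rate without knowing the shape of the noise, and what the best rate is.

We answer both questions for additive, identically distributed errors. The starting point is the idea behind ForestIV \citep{yang}. Several measurements of one quantity that make different mistakes can serve as instruments for one another, and the data can decide which measurement to correct and which instruments to keep. We apply this idea separately at every frequency of the Fourier transform of the posterior mean's numerator. Each replicate supplies one instrumental variable equation, and we use the strongest. Weak instruments, which are the source of ill-posedness in deconvolution, turn out to be harmless: the target is bounded by a multiple of the strength of the best instrument. The resulting procedure replaces Tweedie's formula \citep{efron}, so we call it \textit{TweedieIV}.

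We obtain three main results. First, the posterior mean given all $K$ replicates is identified under first moments alone. Second, its numerator can be estimated uniformly over frequencies at the rate $n^{-1/2+o(1)}$, essentially as if the signals had been observed. This gives a regret bound that adapts to the smoothness of the noise and \textit{improves} as the noise becomes smoother. Third, we prove a lower bound that matches it up to a factor $n^{o(1)}$, which is logarithmic for exponential tails.

\section{TweedieIV with Replicated Measurements}

This section states the problem, derives the instruments, and describes the procedure. Appendix \ref{Literature} reviews the literature, and all proofs are in Appendix \ref{Proofs}.

\subsection{Empirical Bayes Problem Formulation}

Fix $K\ge2$. A unit has a signal $X$ with unknown distribution $G$ and measurements
\begin{equation}\label{eq:model}
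Y_k=X+\varepsilon_k,\qquad k=1,\dots,K.
\end{equation}
The errors are independent of $X$ and of each other, and they share an unknown distribution with mean zero. When this distribution has a density $f$, the Bayes rule for $Y=(Y_1,\dots,Y_K)$ is
\[
\delta(y)=\E[X\mid Y=y]=\frac{q(y)}{p(y)},\qquad
p(y)=\int\prod_k f(y_k-x)\,dG(x),\qquad q(y)=\int x\prod_k f(y_k-x)\,dG(x).
\]
We observe $Y$ for $n$ independent units and build a rule $\widehat\delta$. Its regret on a new unit is
\[
\Reg(\widehat\delta)=\E(\widehat\delta(Y)-X)^2-\E(\delta(Y)-X)^2=\E(\widehat\delta(Y)-\delta(Y))^2 .
\]
To denoise the sample itself, one applies to each unit the rule built from the other $n-1$.

\subsection{Generating Candidate Instruments from Replicates}

Write $\chi(z)=\E e^{zX}$ and $\Phi(z)=\E e^{z\varepsilon_1}$ for complex $z$, and let $L=\Phi'/\Phi$. For a vector $z=(z_1,\dots,z_K)$, independence gives
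\begin{equation}\label{eq:product}
\E[e^{z\cdot Y}]=\chi\Big(\sum_k z_k\Big)\prod_k\Phi(z_k),\qquad
\E[Xe^{z\cdot Y}]=\chi'\Big(\sum_k z_k\Big)\prod_k\Phi(z_k).
\end{equation}
These are the transforms of $p$ and $q$. The first is observable. In the second, replacing $X$ by its measurement $Y_k$ creates a bias, because $\varepsilon_k$ also appears in the exponent. Whenever $\Phi(z_k)\ne0$,
\begin{equation}\label{eq:correct}
\E[Xe^{z\cdot Y}]=\E[Y_ke^{z\cdot Y}]-L(z_k)\,\E[e^{z\cdot Y}].
\end{equation}

The coefficient $L$ can be found by contrasting two replicates. The instrument $e^{iu(Y_1-Y_2)}$ is independent of $X$, so it isolates the error in $Y_1$:
\begin{equation}\label{eq:iv}
L(iu)=\frac{\E[(Y_1-\E Y_1)\,e^{iu(Y_1-Y_2)}]}{\E[e^{iu(Y_1-Y_2)}]} .
\end{equation}
This identity is known in the deconvolution literature \citep{evdokimov}. Its denominator, $|\Phi(iu)|^2$, is the \textit{strength} of the instrument. Where it vanishes, \eqref{eq:product} shows that there is nothing to estimate. This gives our first result, which needs no densities.

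\begin{theorem}\label{thm:id}
Suppose $X$ and $\varepsilon_1$ have finite first moments. Then the distribution of $Y$ determines $\E[X\mid Y]$ almost surely.
\end{theorem}

Under the same conditions $G$ need not be identified. The theorem also fails if the errors may have different distributions. Appendix \ref{Examples} gives both examples.

The same observation has a quantitative form. Equation \eqref{eq:correct} offers $K$ candidate corrections, one for each replicate. Since $K\ge2$, \eqref{eq:product} implies
\begin{equation}\label{eq:key}
|\E e^{iu\cdot Y}|\le\max_k|\Phi(iu_k)|^2,\qquad |\E Xe^{iu\cdot Y}|\le \E|X|\,\max_k|\Phi(iu_k)|^2 .
\end{equation}
An error in \eqref{eq:iv} is inflated by the inverse of the strength, and in \eqref{eq:correct} it is then multiplied by $\E e^{iu\cdot Y}$. If we choose the replicate with the strongest instrument, \eqref{eq:key} says that the second factor cancels the first.

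\subsection{Assumptions and Tilted Instruments}

Fix $M,A,\lambda>0$ and $\gamma\ge1$. Put $V(x)=\lambda|x|^\gamma$ and, for vectors, $V(y)=\sum_kV(y_k)$.

\textit{Assumption 1} (Bounded signal). $|X|\le M$. Otherwise $G$ is arbitrary.

\textit{Assumption 2} (Light tails). $f(x)\le\exp\{-V(x)+A(1+|x|^{\gamma-1})\}$ for all $x$.

\textit{Assumption 3} (Matching tails). $f(x)\ge\exp\{-V(x)-A(1+|x|^{\gamma-1})\}$ for all $x$.

Assumption 3 is needed only for the fastest rates. None of the assumptions requires symmetry or restricts the zeros of $\Phi$. The procedure uses $M,A,\lambda,\gamma$, and Appendix \ref{Practice} removes the need to know $\lambda$.

Let $\ell=\log n$ and $\Lambda=\ell^{1-1/\gamma}+\log\ell$. The symbol $\Gamma$ denotes a factor $e^{C\Lambda}$, where $C$ depends only on the fixed parameters and may change between occurrences. Thus $\Gamma=n^{o(1)}$, and $\Gamma$ is at most a power of $\log n$ when $\gamma=1$. Throughout, $n$ exceeds a constant depending on the same parameters.

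To learn $\delta$ in the tails, we give the frequencies a real part. Define
\[
\cY=\{y:V(y)\le\ell\},\qquad \cS=\{V'(j)/2:\ j\in\mathbb Z,\ |j|\le(\ell/\lambda)^{1/\gamma}+1\},\qquad w(s)=\sup_x e^{sx-V(x)/2},
\]
with $V'(0)=0$. For $s\in\cS^K$ let $W(s)=\prod_kw(s_k)$, so that
\begin{equation}\label{eq:young}
e^{s\cdot y}/W(s)\le e^{V(y)/2}.
\end{equation}
For $y\in\cY$, let $s(y)$ have coordinates $V'(j_k)/2$, where $j_k$ is an integer nearest to $y_k$. For $z=s+iu$ and a random variable $Z$, write
\[
\tr{Z}_z=\frac{\E[Ze^{z\cdot Y}]}{W(s)},\qquad
\tr{Z}^n_z=\frac{\text{sample mean of }Ze^{z\cdot Y}\mathbf 1\{Y\in\cY\}}{W(s)}.
\]
The sample version is available for $Z\in\{1,Y_1,\dots,Y_K\}$. A subscript with two entries is padded with zeros. For scalar $z=s+iu$, put $\varphi(z)=\Phi(z)/w(s)$ and
\[
D(z)=\tr{1}_{(z,\bar z)}=\chi(2s)|\varphi(z)|^2,\qquad
\rho(z,z')=\frac{\tr{Y_1}_{(z,z')}}{\tr{1}_{(z,z')}}=\frac{\chi'(z+z')}{\chi(z+z')}+L(z).
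\]
Here $D(z)$ is the strength of the tilted instrument. Because $L(0)=\E\varepsilon_1=0$, the tilted form of \eqref{eq:iv} is
\begin{equation}\label{eq:tilted}
L(z)=\rho(z,\bar z)-\rho(s,s)+\rho(s,0)-\rho(0,s).
\end{equation}
We write $\widehat D$ and $\widehat L$ for the sample versions, with the convention that a ratio with denominator zero equals zero.

\subsection{Selecting Instruments for Estimation}

One difficulty remains: $L$ has a pole at each zero of $\Phi$. We therefore use \eqref{eq:correct} only at frequencies where the instrument is locally strongest, and interpolate between them. Set
\[
r=\lambda/4,\qquad N=\lceil2\ell\rceil,\qquad m=4KN^2,\qquad \tau=e^{c_1\Lambda}/\sqrt n,\qquad t=e^{c_2\Lambda}/\sqrt n,
\]
where $c_1$ and then $c_2$ are sufficiently large constants. The procedure has three steps.

\subsubsection{Step 1: Selection of Strong Instruments}

Take the intervals $[jr,(j+1)r)$, $j\in\mathbb Z$, that meet $[-n,n]$, and divide each into $m$ equal \textit{cells}. For every $s\in\cS$ and every cell, choose as its \textit{node} a point $u\in n^{-1}\mathbb Z$ of the cell that maximizes $|\widehat D(s+iu)|$. A \textit{box} is a product of $K$ of the intervals. For $s\in\cS^K$, each box contains $m^K$ nodes, obtained by choosing one node for $s_k$ in each coordinate $k$.

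\subsubsection{Step 2: Correction at the Nodes}

For $s\in\cS^K$ and a node $u$, put $z=s+iu$ and choose $k$ to maximize $|\widehat D(z_k)|$. Estimate $\tr{1}_z$ by $\tr{1}^n_z$, and estimate $\tr{X}_z$ by
\begin{equation}\label{eq:node}
\begin{cases}
\tr{Y_k}^n_z-\widehat L(z_k)\,\tr{1}^n_z&\text{if }|\widehat D(z_k)|\ge\tau,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\subsubsection{Step 3: Interpolation and Inversion}

For each $s\in\cS^K$ and each box, fit a complex polynomial of total degree at most $N$ to each of the two sets of node values by least squares. Call the resulting piecewise polynomials $\widehat P_s$ and $\widehat Q_s$. Discard small values and invert:
\[
\widehat q_s(y)=\frac{W(s)e^{-s\cdot y}}{(2\pi)^K}\,\mathrm{Re}\int_{\|u\|_\infty\le n}\widehat Q_s(u)\,\mathbf 1\{|\widehat Q_s(u)|>2t\}\,e^{-iu\cdot y}\,du .
\]
Define $\widehat p_s$ from $\widehat P_s$ in the same way. For $y\in\cY$, the TweedieIV estimate $\widehat\delta(y)$ is the ratio $\widehat q_{s(y)}(y)/\widehat p_{s(y)}(y)$ clipped to $[-M,M]$. Outside $\cY$ it is zero. For fixed $K$, everything before the final integral takes a polynomial number of arithmetic operations.

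\section{Regret of TweedieIV}

\subsection{Theoretical Results}

If the signals were observed in the training sample, a sample mean would estimate $\tr{X}_z$ with error $n^{-1/2+o(1)}$. The replicates achieve the same accuracy.

\begin{theorem}\label{thm:uniform}
Under Assumptions 1--2, with probability at least $1-1/n$,
\[
|\widehat Q_s(u)-\tr{X}_{s+iu}|\le t\quad\text{and}\quad|\widehat P_s(u)-\tr{1}_{s+iu}|\le t
\qquad\text{for all }s\in\cS^K\text{ and }\|u\|_\infty\le n .
\]
\end{theorem}

To state the regret bound, let $a_s(u)=\prod_k|\varphi(s_k+iu_k)|^2$ and
\[
R_n(f)=\frac1n+\max_{s\in\cS^K}\left\{\int_{\|u\|_\infty\le n}\min\{1/n,\,a_s(u)\}\,du+\int_{\|u\|_\infty>n}a_s(u)\,du\right\}.
\]
This is the usual benchmark for Fourier thresholding when the errors themselves are observed and their tilted density is to be estimated. It involves only upper bounds on $|\Phi|$.

\begin{theorem}\label{thm:regret}
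Under Assumptions 1--2, $\Reg(\widehat\delta)\le\Gamma\sqrt{R_n(f)}$. If Assumption 3 also holds, then
\[
\Reg(\widehat\delta)\le\Gamma\,R_n(f).
\]
\end{theorem}

For $\beta>0$, let $\mathcal F_\beta$ be the class of mean-zero densities that satisfy Assumptions 2--3 and the Sobolev condition
\begin{equation}\label{eq:sobolev}
\int(1+u^2)^\beta|\varphi(s+iu)|^2\,du\le Ae^{A|s|}\qquad\text{whenever }w(s)<\infty .
\end{equation}

\begin{theorem}\label{thm:minimax}
Fix $K\ge2$ and $\beta>0$, and let $A$ be large enough in terms of $\beta,\lambda,\gamma,M$. There is $c>0$ such that
\[
c\,n^{-2\beta/(2\beta+1)}\le\inf_{\widetilde\delta}\ \sup_{G,\ f\in\mathcal F_\beta}\Reg(\widetilde\delta)\le\Gamma\,n^{-2\beta/(2\beta+1)},
\]
where the infimum is over all procedures and $G$ ranges over distributions on $[-M,M]$. TweedieIV attains the upper bound without knowing $\beta$. The lower bound holds even if $G$ is known.
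\end{theorem}

The exponent does not depend on $K$, although $\delta$ is a function of $K$ variables. Smoother noise gives nearly parametric regret.

\begin{corollary}\label{cor:examples}
Suppose Assumption 1 holds. Let $U$ be an arbitrary unknown mean-zero variable with $|U|\le b$, independent of the noise to which it is added. With $V$ as shown and $A$ large enough, TweedieIV satisfies the following bounds.
\begin{center}
\begin{tabular}{l c c}
\hline
Noise & $V(x)$ & Regret at most\\
\hline
$N(0,\sigma^2)+U$ & $x^2/(2\sigma^2)$ & $n^{-1}e^{C\sqrt{\log n}}$\\
Standard logistic $+\,U$ & $|x|$ & $n^{-1}(\log n)^C$\\
Standard Laplace $+\,U$ & $|x|$ & $n^{-3/4}(\log n)^C$\\
Uniform on $[-1,1]$, plus $U$ & $|x|$ & $n^{-1/4}(\log n)^C$\\
\hline
\end{tabular}
\end{center}
\end{corollary}

\subsection{Benchmarking with Three Alternative Approaches}

First, regression on held-out replicates, averaged over the choice of replicate, targets $K^{-1}\sum_k\E[X\mid Y_{-k}]$, where $Y_{-k}$ omits $Y_k$. As an illustration, take $K=2$ with standard normal signal and noise. The target is $(Y_1+Y_2)/4$, while the Bayes rule is $(Y_1+Y_2)/3$. The limiting regret is $1/24$, one eighth of the Bayes risk. In return, the method of \citet{aurora} allows the noise distribution to vary across units, which ours does not.

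Second, deconvolution estimates $G$ itself. For Gaussian noise its rates are necessarily logarithmic \citep{fan}, and we know of no polynomial regret bound for the resulting plug-in rule when the shape of the noise is unknown. Theorem \ref{thm:regret} shows that this ill-posedness does not carry over to the posterior mean.

Third, consider a statistician who is told that the noise is exactly $N(0,\sigma^2)$. The mean of the replicates is then sufficient, and the minimax regret over bounded signals is at least of order $n^{-1}(\log n/\log\log n)^2$ \citep{polyanskiy}. The first row of Corollary \ref{cor:examples} is within a factor $n^{o(1)}$ of this bound.

\section{Conclusion and Future Work}

With additive and identically distributed errors, empirical Bayes needs neither the shape of the noise nor a held-out replicate. The replicates supply instruments that are strong wherever the posterior mean has something to be estimated. The resulting minimax exponent is that of direct density estimation.

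Some gaps remain. The bounds in Theorem \ref{thm:minimax} differ by $\Gamma$, and we do not claim that the square-root bound in Theorem \ref{thm:regret} is sharp. The rates assume bounded signals and a fixed $K$. The constants are not optimized, and we have not evaluated the procedure numerically. A natural next question concerns ensembles whose members have different error distributions. Appendix \ref{Examples} shows that some link between those distributions, or some further restriction, will be needed.

\appendix
\section*{Appendix}

\section{Relevant Literature}\label{Literature}

\subsection{Empirical Bayes with Replicates}

\citet{johns} and \citet{krutchkoff} used an additional unbiased measurement as a response in order to learn a posterior mean. The same device underlies experiment splitting \citep{coey} and the Noise2Noise method in imaging \citep{lehtinen}. The closest work is \citet{aurora}, which regresses a held-out replicate on the order statistics of the others and competes with the oracle for $K-1$ replicates. For a known additive noise distribution, \citet{raphan} express the posterior mean through the Fourier multiplier $L$. Equation \eqref{eq:correct} is the replicated form of their formula.

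\subsection{Deconvolution with Repeated Measurements}

\citet{kotlarski} showed that two replicates identify the signal and noise distributions when their characteristic functions do not vanish. Estimators and rates appear in \citet{li}, \citet{delaigle}, \citet{comte} and \citet{kurisu}. \citet{capitao} replace the nonvanishing condition by a tail condition on the signal and obtain logarithmic minimax rates for its density. Identity \eqref{eq:iv} is taken from this literature \citep{evdokimov}, where it is integrated over frequencies to recover $\Phi$. We use it one frequency at a time and never recover $\Phi$. That prediction can be easier than deconvolution was observed, in a regression setting, by \citet{carroll}.

\subsection{Instruments from Ensembles and Other Tools}

\citet{yang} use the trees of a random forest as instruments for one another in a regression, select strong instruments from the data, and choose which tree to treat as the mismeasured covariate. Our Steps 1 and 2 adapt those two selections to the frequency domain. \citet{canen} construct related instruments by sample splitting. Step 3 combines least squares on a polynomial mesh \citep{calvi} with hard thresholding \citep{donoho}. Our contribution is the cancellation based on \eqref{eq:key}, the procedure built on it, and the resulting identification and regret theorems.

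\section{Two Examples on Identification}\label{Examples}

Take $K=2$. Let $\kappa$ be the density proportional to $\sum_{j=-1}^1\operatorname{sinc}^4((x-j)/4)$, where $\operatorname{sinc}x=\sin x/x$. It is symmetric, it is comparable to $(1+|x|)^{-4}$, and its characteristic function vanishes outside $[-1,1]$. All the noise densities below have mean zero.

\textit{The signal distribution need not be identified.} Give the noise the density $\kappa(x)\{1+\cos(10x+\theta)\}$ and the signal the density $\kappa(x)\{1+\cos(20x-2\theta)\}$. The characteristic function of $Y$ is nonzero only near $(0,0)$, $\pm(10,-10)$ and $\pm(10,10)$. In each region the phases involving $\theta$ cancel. Hence the law of $Y$ does not depend on $\theta$, although $G$ does.

\textit{The errors must share a distribution.} For $a\in[0,1]$ and a small fixed $c>0$, give $\varepsilon_1$, $\varepsilon_2$ and $X$ the densities
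\[
\kappa(x)+c\kappa(x-a)\cos10x,\qquad \kappa(x)+c\kappa(x-a)\cos30x,\qquad \kappa(x)+c\kappa(x+a)\cos40x .
\]
The characteristic function of $Y$ is nonzero only near $(0,0)$ and $\pm(10,30)$, and the phases involving $a$ cancel. Near $(10,30)$, however, $\E[Xe^{iu\cdot Y}]$ equals its value at $a=0$ minus $a\,\E[e^{iu\cdot Y}]$. So the posterior mean depends on $a$ while the law of $Y$ does not.

\section{Proofs of Theoretical Results}\label{Proofs}

\subsection{Proof of Theorem \ref{thm:id}}

The law of $Y$ determines $|\Phi(iu_1)|^2=\E e^{iu_1(Y_1-Y_2)}$. If this is zero, then $\E[Xe^{iu\cdot Y}]=0$ by \eqref{eq:product}. Otherwise \eqref{eq:correct} with $k=1$ and \eqref{eq:iv} express $\E[Xe^{iu\cdot Y}]$ through the law of $Y$. We therefore know the Fourier transform of the finite signed measure $\E[X\mid Y=y]\,P(Y\in dy)$. This determines the measure and its density with respect to the law of $Y$. \qed

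\subsection{Three Preliminary Lemmas}

Assumptions 1--2 are in force for the upper bounds. Note that $|\cS|\le C\ell$ and $\max_{s\in\cS}|s|\le C\ell^{1-1/\gamma}$.

\begin{lemma}\label{lem:tails}
\begin{enumerate}
\item[(i)] On $\cY$ we have $p\le\Gamma e^{-V}$. Under Assumption 3, also $p\ge e^{-V}/\Gamma$ on $\cY$.
\item[(ii)] $\int_{\cY^c}(1+\|y\|_1)e^{\theta V(y)}p(y)\,dy\le\Gamma n^{\theta-1}$ for $\theta\in\{0,1/2\}$.
\item[(iii)] $\E[(1+\|Y\|_1)e^{V(Y)/2+r\|Y\|_1}]\le C$, and the same holds with $\varepsilon_1$ in place of $Y$.
\item[(iv)] For $y\in\cY$ and $s=s(y)$, we have $e^{V(y)}\le\Gamma e^{2s\cdot y}/W(s)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|x|\le M$ we have $|V(y_k-x)-V(y_k)|\le C(1+|y_k|^{\gamma-1})$. Hence
\[
\log p(y)\le-V(y)+C\{1+V(y)^{1-1/\gamma}\},
\]
and Assumption 3 gives the corresponding lower bound. This proves (i). It also proves (iii), since $r=\lambda/4$.

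The set $\{V\le v\}$ has volume proportional to $v^{K/\gamma}$. Substituting $V=\ell+v$ and using $(\ell+v)^{1-1/\gamma}\le\ell^{1-1/\gamma}+v^{1-1/\gamma}$ bounds the integral in (ii) by
\[
\Gamma n^{\theta-1}\int_0^\infty(1+v)^{K+1}e^{-(1-\theta)v+Cv^{1-1/\gamma}}\,dv\le\Gamma n^{\theta-1}.
\]

For (iv), let $j$ be the integer vector defining $s(y)$. By convexity, the supremum defining $w(s_k)$ is attained at $j_k$. Thus $e^{2s\cdot y}/W(s)^2=\exp\{V(j)+2s\cdot(y-j)\}$. Both $|V(j)-V(y)|$ and $|s\cdot(y-j)|$ are at most $C\ell^{1-1/\gamma}$.
\end{proof}

Write $\varphi'(s+iu)$ for $\Phi'(s+iu)/w(s)$. By \eqref{eq:young} and part (iii), there is a constant $C_0\ge1$ with $|\varphi|,|\varphi'|\le C_0$ whenever the real part lies in $\cS$. Put $B=\exp(KM\max_{s\in\cS}|s|)\le\Gamma$. For $s\in\cS$, both $\chi(s)$ and $\chi(2s)$ lie in $[1/B,B]$. By \eqref{eq:product}, for $s\in\cS^K$,
\begin{equation}\label{eq:size}
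|\tr{1}_{s+iu}|+|\tr{X}_{s+iu}|\le(1+M)B\prod_k|\varphi(s_k+iu_k)| .
\end{equation}

\begin{lemma}\label{lem:conc}
Let $\eta=e^{c_0\Lambda}/\sqrt n$ with $c_0$ large enough. With probability at least $1-1/n$,
\[
|\tr{Z}^n_{s+iu}-\tr{Z}_{s+iu}|\le\eta
\]
for all $Z\in\{1,Y_1,\dots,Y_K\}$, $s\in\cS^K$ and $u\in(n^{-1}\mathbb Z\cap[-2n,2n])^K$.
\end{lemma}

\begin{proof}
By \eqref{eq:young}, each summand has modulus at most $(1+\|Y\|_1)e^{V(Y)/2}\mathbf 1\{Y\in\cY\}\le\Gamma\sqrt n$. By Lemma \ref{lem:tails}(i), its second moment is at most $\Gamma\operatorname{vol}(\cY)\le\Gamma$. There are at most $n^C$ choices of $(Z,s,u)$. Bernstein's inequality for the real and imaginary parts and a union bound give deviations of at most
\[
C\big(\sqrt{\Gamma\ell/n}+\Gamma\sqrt n\,\ell/n\big)\le\Gamma/\sqrt n .
\]
The bias from truncating to $\cY$ is at most $\Gamma/\sqrt n$, by Lemma \ref{lem:tails}(ii) with $\theta=1/2$.
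\end{proof}

Call this event $\cE$. It covers every sample transform that the procedure evaluates, including those at the data-dependent nodes.

We use Markov's inequality \citep{borwein}: a polynomial $P$ of degree at most $N$ satisfies $\sup_J|P'|\le2N^2|J|^{-1}\sup_J|P|$ on every interval $J$. The complex case follows by applying the real case to $\mathrm{Re}(e^{i\theta}P)$.

\begin{lemma}\label{lem:poly}
\begin{enumerate}
\item[(i)] For $s\in\cS^K$ and $Z\in\{1,X\}$, the function $u\mapsto\tr{Z}_{s+iu}$ is within $C/n$ of a polynomial of total degree at most $N$ on each box.
\item[(ii)] For $s\in\cS$ and any interval $J$ with $|J|\le r$,
\[
\sup_{u\in J}|\varphi'(s+iu)|\le\frac{CN^2}{|J|}\Big(\sup_{u\in J}|\varphi(s+iu)|+\frac1n\Big).
\]
\item[(iii)] For a polynomial $P$ of total degree at most $N$, the supremum of $|P|$ over a box is at most twice its maximum over the nodes of that box.
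\end{enumerate}
\end{lemma}

\begin{proof}
For real $x$, the Taylor polynomials of $e^{ix}$ of degrees $N-1$ and $N$ have error at most $2^{-N}e^{2|x|}$. Apply this with $x=(u-u_0)\cdot Y$, where $u_0$ is the center of the box, so that $2|x|\le r\|Y\|_1$. Since $2^{-N}\le1/n$, part (i) follows from \eqref{eq:young} and Lemma \ref{lem:tails}(iii).

The same argument shows that the degree $N$ Taylor polynomial of $u\mapsto\varphi(s+iu)$ at the midpoint of $J$ approximates both the function and its derivative within $C/n$. Markov's inequality then gives (ii).

For (iii), each point of the box is within $r/m$ of a node in every coordinate. Markov's inequality bounds each partial derivative by $(2N^2/r)\sup|P|$. Hence
\[
\sup|P|\le\max_{\text{nodes}}|P|+\frac{2KN^2}{m}\sup|P|,
\]
and $2KN^2/m=1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniform}}

Choose $c_1$ so that $\tau\ge4C_0B^2\eta$, and work on $\cE$. We first show that \eqref{eq:node} is within $\Gamma\eta$ of $\tr{X}_z$ at every node.

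Let $k$ be the selected replicate and put $d=D(z_k)$. The selection rule gives $D(z_j)\le d+2\eta$ for every $j$, so $|\varphi(z_j)|^2\le B(d+2\eta)$. Use this for two of the factors in \eqref{eq:size}, and use the bound $C_0$ for the rest. We obtain the tilted form of \eqref{eq:key}:
\begin{equation}\label{eq:cancel}
|\tr{1}_z|+|\tr{X}_z|\le\Gamma(d+\eta).
\end{equation}

\textit{Case 1: all instruments are weak.} If $|\widehat D(z_k)|<\tau$, then $d\le\tau+\eta\le\Gamma\eta$. The estimate is zero, and \eqref{eq:cancel} gives $|\tr{X}_z|\le\Gamma\eta$.

\textit{Case 2: the selected instrument is strong.} Now $d\ge\tau-\eta\ge3C_0B^2\eta$. Write $z_k=\sigma+iv$, and let $J$ be the cell whose node is $v$.

We begin by bounding $L$. The function $u\mapsto D(\sigma+iu)$ is Lipschitz with constant $2BC_0^2$, and every point of $J$ is within $2/n$ of a grid point in $J$. For $c_0$ large enough, the choice of node therefore gives
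\[
\sup_{u\in J}D(\sigma+iu)\le d+3\eta\le2d .
\]
Thus $\sup_{u\in J}|\varphi(\sigma+iu)|\le\sqrt2\,|\varphi(z_k)|$. Also $|\varphi(z_k)|\ge\sqrt{d/B}\ge1/n$. Lemma \ref{lem:poly}(ii), with $|J|=r/m$, yields $|L(z_k)|\le\Gamma$. Next, $|\varphi(\sigma+iu)|\le\varphi(\sigma)$ for every $u$, and in particular $\varphi(\sigma)\ge1/n$. The same lemma on $[-r/2,r/2]$ yields $|L(\sigma)|\le\Gamma$. Since $|\chi'/\chi|\le M$ at real arguments, all four ratios in \eqref{eq:tilted} have modulus at most $\Gamma$.

Their denominators satisfy
\[
\tr{1}_{(z_k,\bar z_k)}=d,\qquad
\tr{1}_{(\sigma,\sigma)}=\chi(2\sigma)\varphi(\sigma)^2\ge d,\qquad
\tr{1}_{(\sigma,0)}=\tr{1}_{(0,\sigma)}=\chi(\sigma)\varphi(\sigma)\ge\frac{\varphi(\sigma)^2}{C_0B}\ge\frac{d}{C_0B^2}.
\]
Each is at least $3\eta$. If a ratio $a/b$ has $b\ge3\eta$ and both its terms are perturbed by at most $\eta$, it changes by at most $3\eta(1+|a/b|)/(2b)$. Consequently
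\begin{equation}\label{eq:Lerror}
|\widehat L(z_k)-L(z_k)|\le\Gamma\eta/d .
\end{equation}
By \eqref{eq:correct}, the error of \eqref{eq:node} equals
\[
\big(\tr{Y_k}^n_z-\tr{Y_k}_z\big)-L(z_k)\big(\tr{1}^n_z-\tr{1}_z\big)-\big(\widehat L(z_k)-L(z_k)\big)\tr{1}^n_z .
\]
The first two terms are at most $\Gamma\eta$ in modulus. For the third, \eqref{eq:cancel} and $d\ge\eta$ give $|\tr{1}^n_z|\le\Gamma d$, which cancels the factor $1/d$ in \eqref{eq:Lerror}. This proves the claim at the nodes.

\textit{Interpolation.} Fix a box, and let $P$ be the polynomial of Lemma \ref{lem:poly}(i) for $Z=X$. The node estimates differ from $P$ by at most $\Gamma\eta$. The least squares fit is unique by Lemma \ref{lem:poly}(iii), and it is an orthogonal projection that fixes $P$. So the Euclidean norm of $\widehat Q_s-P$ over the nodes is at most $m^{K/2}\Gamma\eta\le\Gamma\eta$. Parts (iii) and (i) of Lemma \ref{lem:poly} now give $|\widehat Q_s(u)-\tr{X}_{s+iu}|\le\Gamma\eta$ on the whole box. The same argument applies to $\widehat P_s$, whose node errors are at most $\eta$. Finally, choose $c_2$ so that $t$ exceeds these bounds. \qed

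\subsection{Proof of Theorem \ref{thm:regret}}

If $|\widehat a-a|\le t$, then $|\widehat a\,\mathbf 1\{|\widehat a|>2t\}-a|\le3\min\{t,|a|\}$. The function $u\mapsto\tr{X}_{s+iu}$ is the Fourier transform of $q(y)e^{s\cdot y}/W(s)$, and $u\mapsto\tr{1}_{s+iu}$ is that of $p(y)e^{s\cdot y}/W(s)$. On $\cE$, Theorem \ref{thm:uniform}, \eqref{eq:size} and Plancherel's identity therefore give
\[
\int\big\{(\widehat q_s-q)^2+(\widehat p_s-p)^2\big\}\frac{e^{2s\cdot y}}{W(s)^2}\,dy\le\Gamma R_n(f)\qquad\text{for every }s\in\cS^K.
\]
For $y\in\cY$, write $\widehat q$ and $\widehat p$ for the estimates with $s=s(y)$, and put $\Delta=|\widehat q-q|+M|\widehat p-p|$. Apply Lemma \ref{lem:tails}(iv) and sum over the at most $\Gamma$ values of $s$:
\begin{equation}\label{eq:weighted}
\int_\cY\Delta^2e^{V}\,dy\le\Gamma R_n(f).
\end{equation}

The value $\widehat\delta(y)$ minimizes $|a\widehat p-\widehat q|$ over $|a|\le M$. Since $|\delta|\le M$ and $\delta p=q$, it follows that $|\widehat\delta\widehat p-\widehat q|\le|\delta\widehat p-\widehat q|\le\Delta$. Hence
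\[
|\widehat\delta-\delta|\,p=|\widehat\delta p-q|\le M|p-\widehat p|+|\widehat\delta\widehat p-\widehat q|+|\widehat q-q|\le2\Delta .
\]
Together with $|\widehat\delta-\delta|\le2M$, this gives
\[
(\widehat\delta-\delta)^2p\le\min\{4M\Delta,\ 4\Delta^2/p\}\qquad\text{on }\cY.
\]
By Cauchy--Schwarz and \eqref{eq:weighted}, $\int_\cY\Delta\le(\int e^{-V})^{1/2}(\Gamma R_n(f))^{1/2}$. Under Assumption 3, Lemma \ref{lem:tails}(i) and \eqref{eq:weighted} give $\int_\cY\Delta^2/p\le\Gamma R_n(f)$. The event $\cE^c$ and the region $\cY^c$ contribute at most $4M^2(1/n+\Gamma/n)$, by Lemmas \ref{lem:conc} and \ref{lem:tails}(ii). Both bounds follow. \qed

\subsection{Proof of Theorem \ref{thm:minimax}}

\textit{Upper bound.} For $0<\theta<1$ we have $\min\{1/n,x\}\le n^{\theta-1}x^\theta$. Also $\int|\varphi(s+iu)|^2du\le C$ for $s\in\cS$, by Plancherel's identity, \eqref{eq:young} and Assumption 2. Thus
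\begin{equation}\label{eq:Rbound}
R_n(f)\le\frac1n+n^{\theta-1}\Big(\max_{s\in\cS}\int|\varphi(s+iu)|^{2\theta}du\Big)^K+C\max_{s\in\cS}\int_{|u|>n}|\varphi(s+iu)|^2du .
\end{equation}
Take $\theta=1/(2\beta+1)+1/\ell$. Then $2\beta\theta/(1-\theta)\ge1+1/\ell$, so H\"older's inequality and \eqref{eq:sobolev} give
\[
\int|\varphi(s+iu)|^{2\theta}du\le\big(Ae^{A|s|}\big)^\theta\Big(\int(1+u^2)^{-\beta\theta/(1-\theta)}du\Big)^{1-\theta}\le\Gamma .
\]
The last term of \eqref{eq:Rbound} is at most $\Gamma n^{-2\beta}$. Hence $R_n(f)\le\Gamma n^{-2\beta/(2\beta+1)}$, and Theorem \ref{thm:regret} applies.

\textit{Lower bound.} We use Assouad's argument \citep{tsybakov}. Let $G$ be uniform on $\{-M,M\}$, and let $f_0$ be the density proportional to $\exp\{-\lambda(1+x^2)^{\gamma/2}\}$. Fix a smooth nonzero function $g$ supported in $(0,1)$ with $\int g=\int xg(x)\,dx=0$. Put $J=\lceil n^{1/(2\beta+1)}\rceil$ and $h=M/J$. For $\omega\in\{0,1\}^J$, define
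\[
f_\omega(x)=f_0(x)+c_*h^\beta\sum_{j=0}^{J-1}\omega_j\,g(x/h-j).
\]
For small $c_*>0$, each $f_\omega$ is a mean-zero density with $|f_\omega-f_0|\le f_0/2$. It therefore satisfies Assumptions 2--3 for large $A$.

To check \eqref{eq:sobolev}, let $H^\nu$ denote the Sobolev space of order $\nu$. For an integer $\nu\ge0$, differentiation and \eqref{eq:young} give
\[
\|e^{sx}f_0\|_{H^\nu}\le C(1+|s|)^\nu w(s),\qquad \|e^{sx}(f_\omega-f_0)\|_{H^\nu}\le Ce^{C|s|}h^{\beta-\nu}.
\]
Interpolate between $\nu=0$ and $\nu=\lceil\beta\rceil$, and use $w\ge1$. This shows that $f_\omega\in\mathcal F_\beta$ for large $A$.

Consider the disjoint sets $T_j=[M+jh,\,M+(j+1)h)\times[3M,4M]^{K-1}$ for $0\le j<J$. On $T_j$, the only one of the arguments $y_k\pm M$ that lies in the perturbed interval $[0,M]$ is $y_1-M$. The Bayes rule there is
\[
\delta_\omega(y)=M\,\frac{\alpha f_\omega(y_1-M)-\alpha'}{\alpha f_\omega(y_1-M)+\alpha'},\qquad
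\alpha=\prod_{k\ge2}f_0(y_k-M),\qquad \alpha'=\prod_kf_0(y_k+M).
\]
It depends on $\omega$ only through $\omega_j$. Its derivative with respect to $f_\omega(y_1-M)$ and the density of $Y$ are both bounded below by positive constants. So the two versions of $\delta_\omega$ on $T_j$ are at squared $L^2(T_j)$ distance at least $c\,h^{2\beta+1}$, for some $c>0$.

Suppose $\omega$ and $\omega'$ differ only in coordinate $j$. By data processing, the Kullback--Leibler divergence between the two laws of the sample is at most
\[
nK\int\frac{(f_\omega-f_{\omega'})^2}{f_{\omega'}}\le Cc_*^2\,nh^{2\beta+1}\le\frac12
\]
for small $c_*$. By Pinsker's inequality their total variation distance is at most $1/2$. Any rule is at least half the above $L^2(T_j)$ distance away from one of the two versions. Its two expected squared errors on $T_j$ therefore sum to at least $c\,h^{2\beta+1}/8$. Averaging over $\omega$ and summing over $j$ gives a regret of at least a constant times $Jh^{2\beta+1}=Mh^{2\beta}$, which has order $n^{-2\beta/(2\beta+1)}$. \qed

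\subsection{Proof of Corollary \ref{cor:examples}}

Adding $U$ preserves the tail assumptions, with a larger $A$, and multiplies $|\Phi(s+iu)|$ by at most $e^{b|s|}$. The first three rows satisfy Assumptions 2--3, and the last satisfies Assumption 2.

In the Gaussian row $w(s)=e^{\sigma^2s^2}$, so
\[
|\varphi(s+iu)|\le e^{b|s|-\sigma^2s^2/2-\sigma^2u^2/2}\le Ce^{-\sigma^2u^2/2}.
\]
In the other rows $|s|\le1/2$ and $w=1$. The transforms before adding $U$ are $\pi z/\sin\pi z$, $1/(1-z^2)$ and $\sinh z/z$. Their moduli are at most $Ce^{-|u|}$, $C(1+|u|)^{-2}$ and $C(1+|u|)^{-1}$, respectively.

Apply \eqref{eq:Rbound} with $\theta=1/\ell$ in the first two rows, $\theta=1/4+1/\ell$ in the third, and $\theta=1/2+1/\ell$ in the fourth. This bounds $R_n(f)$ by $\Gamma n^{-1}$, $\Gamma n^{-1}$, $\Gamma n^{-3/4}$ and $\Gamma n^{-1/2}$. Theorem \ref{thm:regret} completes the proof. \qed

\section{Using TweedieIV with an Unknown Tail Scale}\label{Practice}

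Suppose Assumptions 1--3 hold with $\lambda$ known only to lie in a compact subinterval of $(0,\infty)$. This covers, for example, the first row of Corollary \ref{cor:examples} with unknown $\sigma$. Split the data into two samples of size $n$, and let $\vartheta$ be the $\lceil\ell^2\rceil$-th largest value of $|Y_1|$ in the first.

Integrating the two tail bounds gives
\[
|\log P(|Y_1|>x)+\lambda x^\gamma|\le C(1+x^{\gamma-1})\qquad\text{for }x\ge0.
\]
By Chernoff's bound, with probability at least $1-1/n$ the tail probability at $\vartheta$ is within a factor 2 of $\ell^2/n$. On that event $|\lambda\vartheta^\gamma-\ell|\le c_3\Lambda$ for a constant $c_3$. So $\widehat\lambda=(\ell-c_3\Lambda)/\vartheta^\gamma$ satisfies
\[
\lambda-C\Lambda/\ell\le\widehat\lambda\le\lambda .
\]

Run TweedieIV on the second sample with $\widehat V(x)=\widehat\lambda|x|^\gamma$. Assumption 2 holds for $\widehat V$. Assumption 3 entered the proof only through the lower bound in Lemma \ref{lem:tails}(i). That bound persists, because $V-\widehat V\le C\Lambda$ on $\{\widehat V\le\ell\}$. Finally, decreasing $\lambda$ increases $w$, so the upper bounds on $|\varphi|$ remain valid. The failure event adds at most $4M^2/n$ to the regret. The upper bound of Theorem \ref{thm:minimax} and the first three rows of Corollary \ref{cor:examples} therefore hold without knowledge of $\lambda$.

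\begin{thebibliography}{99}

\bibitem[Borwein and Erd\'elyi(1995)]{borwein} Borwein, P. and Erd\'elyi, T. (1995). \textit{Polynomials and Polynomial Inequalities}. Springer.

\bibitem[Calvi and Levenberg(2008)]{calvi} Calvi, J.-P. and Levenberg, N. (2008). Uniform approximation by discrete least squares polynomials. \textit{Journal of Approximation Theory}, 152:82--100.

\bibitem[Canen and Enamorado(2026)]{canen} Canen, N. and Enamorado, T. (2026). When predictions become regressors: A split-sample correction for biases in downstream inference. arXiv:2608.02909.

\bibitem[Capitao-Miniconi et~al.(2024)]{capitao} Capitao-Miniconi, J., Gassiat, \'E., and Leh\'ericy, L. (2024). Deconvolution of repeated measurements corrupted by unknown noise. arXiv:2409.02014.

\bibitem[Carroll et~al.(2009)]{carroll} Carroll, R.~J., Delaigle, A., and Hall, P. (2009). Nonparametric prediction in measurement error models. \textit{Journal of the American Statistical Association}, 104:993--1003.

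\bibitem[Coey and Cunningham(2019)]{coey} Coey, D. and Cunningham, T. (2019). Improving treatment effect estimators through experiment splitting. In \textit{The World Wide Web Conference}.

\bibitem[Comte and Kappus(2015)]{comte} Comte, F. and Kappus, J. (2015). Density deconvolution from repeated measurements without symmetry assumption on the errors. \textit{Journal of Multivariate Analysis}, 140:31--46.

\bibitem[Delaigle et~al.(2008)]{delaigle} Delaigle, A., Hall, P., and Meister, A. (2008). On deconvolution with repeated measurements. \textit{Annals of Statistics}, 36:665--685.

\bibitem[Donoho and Johnstone(1994)]{donoho} Donoho, D.~L. and Johnstone, I.~M. (1994). Ideal spatial adaptation by wavelet shrinkage. \textit{Biometrika}, 81:425--455.

\bibitem[Efron(2011)]{efron} Efron, B. (2011). Tweedie's formula and selection bias. \textit{Journal of the American Statistical Association}, 106:1602--1614.

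\bibitem[Evdokimov and White(2012)]{evdokimov} Evdokimov, K. and White, H. (2012). Some extensions of a lemma of Kotlarski. \textit{Econometric Theory}, 28:925--932.

\bibitem[Fan(1991)]{fan} Fan, J. (1991). On the optimal rates of convergence for nonparametric deconvolution problems. \textit{Annals of Statistics}, 19:1257--1272.

\bibitem[Ignatiadis et~al.(2023)]{aurora} Ignatiadis, N., Saha, S., Sun, D.~L., and Muralidharan, O. (2023). Empirical Bayes mean estimation with nonparametric errors via order statistic regression on replicated data. \textit{Journal of the American Statistical Association}, 118:987--999.

\bibitem[Jiang and Zhang(2009)]{jiang} Jiang, W. and Zhang, C.-H. (2009). General maximum likelihood empirical Bayes estimation of normal means. \textit{Annals of Statistics}, 37:1647--1684.

\bibitem[Johns(1957)]{johns} Johns, M.~V. (1957). Non-parametric empirical Bayes procedures. \textit{Annals of Mathematical Statistics}, 28:649--669.

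\bibitem[Kotlarski(1967)]{kotlarski} Kotlarski, I. (1967). On characterizing the gamma and the normal distribution. \textit{Pacific Journal of Mathematics}, 20:69--76.

\bibitem[Krutchkoff(1967)]{krutchkoff} Krutchkoff, R.~G. (1967). A supplementary sample non-parametric empirical Bayes approach to some statistical decision problems. \textit{Biometrika}, 54:451--458.

\bibitem[Kurisu and Otsu(2022)]{kurisu} Kurisu, D. and Otsu, T. (2022). On the uniform convergence of deconvolution estimators from repeated measurements. \textit{Econometric Theory}, 38:172--193.

\bibitem[Lehtinen et~al.(2018)]{lehtinen} Lehtinen, J., Munkberg, J., Hasselgren, J., Laine, S., Karras, T., Aittala, M., and Aila, T. (2018). Noise2Noise: Learning image restoration without clean data. In \textit{International Conference on Machine Learning}.

\bibitem[Li and Vuong(1998)]{li} Li, T. and Vuong, Q. (1998). Nonparametric estimation of the measurement error model using multiple indicators. \textit{Journal of Multivariate Analysis}, 65:139--165.

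\bibitem[Polyanskiy and Wu(2021)]{polyanskiy} Polyanskiy, Y. and Wu, Y. (2021). Sharp regret bounds for empirical Bayes and compound decision problems. arXiv:2109.03943.

\bibitem[Raphan and Simoncelli(2011)]{raphan} Raphan, M. and Simoncelli, E.~P. (2011). Least squares estimation without priors or supervision. \textit{Neural Computation}, 23:374--420.

\bibitem[Robbins(1956)]{robbins} Robbins, H. (1956). An empirical Bayes approach to statistics. In \textit{Proceedings of the Third Berkeley Symposium on Mathematical Statistics and Probability}, volume 1, pages 157--163.

\bibitem[Tsybakov(2009)]{tsybakov} Tsybakov, A.~B. (2009). \textit{Introduction to Nonparametric Estimation}. Springer.

\bibitem[Yang et~al.(2020)]{yang} Yang, M., McFowland III, E., Burtch, G., and Adomavicius, G. (2020). Achieving reliable causal inference with data-mined variables: A random forest approach to the measurement error problem. arXiv preprint.

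\end{thebibliography}

\end{document}
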